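\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\allowdisplaybreaks

\begin{document}
\title[$p$-harmonic measure below the conformal exponent]
{The size of $p$-harmonic measure below the conformal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the size of the measure $\mu$ in the equation
\begin{equation*}
\dv(|\nabla u|^{p-2}\nabla u)=\mu
\end{equation*}
on the zero set of a non-negative $p$-subharmonic function $u$ in an open
subset of $\R^n$. For every $n\ge 3$ we find $p_0<n$ such that, for
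$p_0<p\le n$, this part of $\mu$ is carried by a set of $\sigma$-finite
$(n-1)$-dimensional Hausdorff measure.

In particular, for $p>p_0$ the $p$-harmonic measure of an arbitrary domain
has dimension at most $n-1$. Thus the range $p\ge n$ in the theorem of Akman,
Lewis and Vogel, which is optimal in the plane, is not optimal in any higher
dimension. Their uniform fatness assumption for $p=n$ is removed as well.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with non-negative solutions $u$ of the equation
\begin{equation}\label{eq}
\Delta_p u:=\dv(|\nabla u|^{p-2}\nabla u)=\mu\quad\text{in }O,
\end{equation}
where $O\subseteq\R^n$ is open, $1<p<\infty$, and $\mu\ge0$ is a Radon measure.
We always take the upper semicontinuous, $p$-subharmonic representative of $u$.
It is locally bounded and belongs to $W^{1,p}_{\mathrm{loc}}(O)$; see
\cite{HKM} for these and other standard facts of nonlinear potential theory.

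The principal example is a positive $p$-harmonic function in $D\cap O$, where
$D$ is a domain, which vanishes continuously on $\partial D\cap O$ and is
extended by zero to $O\setminus D$. Then $\mu$ is supported on $\partial D$,
and is called the \emph{$p$-harmonic measure} associated with $u$. If $p=2$
and $u$ is a Green function, this is the usual harmonic measure.

The problem is to find the exponents $p$ for which $p$-harmonic measure is
always carried by a set of Hausdorff dimension at most $n-1$. Positive results
in space have been confined to $p\ge n$ (\cite{LNV}, \cite{ALV1},
\cite{ALV2}). It has been conjectured that for $n\ge3$ the bound persists for
all $p>p_0$, with some $p_0\in(2,n)$; to our knowledge, the conjecture is due
to the authors of these papers. We prove it in the following stronger form.

\begin{theorem}\label{main}
For every $n\ge3$ there is $p_0=p_0(n)<n$ with the following property. If
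$p_0<p\le n$ and $u\ge0$ satisfies \eqref{eq}, then
\begin{equation}\label{density}
\limsup_{r\to0}\frac{\mu(B(x,r))}{r^{n-1}}>0
\quad\text{for $\mu$-almost all }x\in\{u=0\}.
\end{equation}
\end{theorem}

The set where the upper density in \eqref{density} is positive has
$\sigma$-finite $\mathcal H^{n-1}$ measure. Adding the case $p>n$ from
\cite{ALV1}, we obtain the next statement, in which nothing is assumed about
the boundary.

\begin{cor}\label{maincor}
Let $n\ge3$ and $p>p_0(n)$. Then every $p$-harmonic measure in $\R^n$ is carried
by a set of $\sigma$-finite $\mathcal H^{n-1}$ measure. In particular, its upper
Hausdorff dimension is at most $n-1$.
\end{cor}

For $p=n=2$, the dimension bound is due to Makarov \cite{M} in the simply
connected case and to Jones and Wolff \cite{JW} in general;
$\sigma$-finiteness was proved by Wolff \cite{W1}. For $1<p<2$ there are planar
snowflakes whose $p$-harmonic measure has dimension greater than one
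(\cite{BL}; see also \cite{LNP}). Hence Theorem~\ref{main} is false for $n=2$.

For $n\ge3$ and $p\ge n$, Lewis, Nystr\"om and Vogel \cite{LNV} proved
$\sigma$-finiteness in sufficiently flat Reifenberg domains. Akman, Lewis and
Vogel \cite{ALV1} extended this to arbitrary boundaries if $p>n$, and to
uniformly fat boundaries if $p=n$. These proofs use the fact that
$\log|\nabla u|$ is a subsolution of the linearized equation. For $p<n$ this
fails already for the fundamental solution.

For $n\ge3$ and $p=2$, the dimension is bounded away from $n$ by Bourgain's
theorem \cite{B}, but it can exceed $n-1$ (\cite{W2}, \cite{LVV}). Thus
necessarily $p_0(n)\ge2$. Very recently Colbrook and Sadeghi \cite{CS}, and
independently Badger and Jain \cite{BJ}, showed that the dimension of harmonic
measure is less than $n-1+e^{-2}$. Our proof gives a value of $p_0(n)$ close to
$n$, and we do not determine the best one.

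As in \cite{JW}, \cite{W1} and \cite{ALV1}, we modify the function, and then
prove a lower bound for the integral of $\log|\nabla u|$ against the flux
through a level set. In place of the subsolution property we count contacts of
$u$ with radial upper supports, and estimate the Jacobian of the contact map by
the arithmetic--geometric mean inequality. For $p=2$ this method, which
descends from the Aleksandrov--Bakelman--Pucci estimate, is due to Badger and
Jain \cite{BJ}; see \cite{CS} for a related argument.

The inequalities of \cite{BJ} are strict for a half-space, and therefore lead
to bounds greater than $n-1$. In Sec.~\ref{covering} we prove a covering
inequality whose error comes only from the points where the normalized Hessian
of $u$ is large. Here we use the maximum principle, the condition $p>n-1$, and
the Lipschitz truncation of Acerbi and Fusco \cite{AF}. In Sec.~\ref{pointwise}
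we show that the averaged Jacobian has a deficit which controls the whole
Hessian, even for radial functions. If $n\ge3$ and $p$ is close to $n$, the
deficit absorbs the error (Sec.~\ref{integral}). Theorem~\ref{main} is deduced
in Sec.~\ref{general}.

\section{Radial supports and the contact map}\label{contact}

From now on $n\ge3$ and $n-\frac14\le p\le n$. We set
\begin{equation*}
p'=\frac p{p-1},\qquad \theta=\frac{p-1}{n-1},\qquad
\delta=1-\theta=\frac{n-p}{n-1}.
\end{equation*}
Until Sec.~\ref{general}, positive constants $c,C$ depend only on $n$, and
other dependence is shown by a subscript. For matrices, $|\cdot|$ is the
operator norm.

A continuous function $w\colon\R^n\to[0,\infty)$ is called \emph{admissible} if
there is a ball $B_0=B(0,R_0)$, $R_0<1$, such that:
\begin{itemize}
\item[(A1)] in $\{w>0\}$ the function $w$ is $C^1$, it is $C^\infty$ where
$\nabla w\ne0$, and $|\nabla w|^{(p-2)/2}\nabla w\in W^{1,2}_{\mathrm{loc}}$;
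\item[(A2)] $w$ is $p$-subharmonic near $\overline{B_0}$, and
$0\le\Delta_pw\le C_w|\nabla w|^p/w$ in $B_0\cap\{w>0\}$;
\item[(A3)] $w>0$ and $\nabla w\ne0$ outside $B_0$, and $w$ is a constant
multiple of $|x|$ for $|x|\ge1$.
\end{itemize}
Fix such a function and a number $0<a<a_0:=\frac12\min_{\R^n\setminus B_0}w$.
In Sections \ref{contact}--\ref{integral} we write
\begin{equation*}
u=(w-a)_+,\qquad \Omega=\{u>0\}.
\end{equation*}
Constants $C_w$ will not depend on $a$. By (A2) and (A3), $u$ satisfies the
\emph{maximum principle}: its maximum over a closed ball is attained on the
boundary sphere.

At points of $\Omega$ where $\nabla u\neq0$, set
\begin{equation*}
\nu=\frac{\nabla u}{|\nabla u|},\quad \ell=\frac u{|\nabla u|},\quad
m=\frac{|\nabla u|^p}u,\quad
H=\frac{u\,D^2u}{|\nabla u|^2}=\begin{pmatrix}\kappa&h^T\\ h&S\end{pmatrix},
\end{equation*}
where the blocks refer to an orthonormal basis with first vector $\nu$.
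Integrals involving these quantities are taken over such points only. We have
\begin{equation}\label{deriv}
\nabla\ell=\nu-H\nu,\qquad D\nu=\frac{(I-\nu\otimes\nu)H}{\ell},\qquad
\nabla\log m=\frac{pH\nu-\nu}{\ell},
\end{equation}
and
\begin{equation}\label{def-e}
\Delta_pu=me,\qquad e:=\tr S+(p-1)\kappa .
\end{equation}
By (A1) and (A2),
\begin{equation}\label{finite}
0\le e\le C_w\ \text{ in }B_0,\qquad \int_{B_0}e\,m\,dx\le C_w,\qquad
\int_{B_0}|H|\,m\,dx<\infty .
\end{equation}
By (A3), $|H|+m\le C_w$ outside $B_0$, and $|H|\le1$ for $|x|\ge1$.

Let $\eps>0$ be a small number depending only on $n$, to be fixed in
Sec.~\ref{covering}. Given parameters $k\ge1/\eps$ and $\sigma>0$, put
\begin{equation*}
\eta=\frac1k,\qquad q=p+(p-1)\eta,\qquad
\rho(t)=\eta\Big(\frac{t^{p-1}}\sigma\Big)^{1/p}.
\end{equation*}
On the bounded open set $Z=\{x\in\Omega\colon m>\sigma\}$ define $z$, $r$ and
$V$ by
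\begin{equation}\label{def-V}
m=\sigma(1+z)^q,\qquad r=\eta z,\qquad V=-r\ell\nu ,
\end{equation}
and let $r=0$, $V=0$ in $\Omega\setminus Z$. Then $r$ and $V$ are locally
Lipschitz in $\Omega$. Since $(\rho(u)/\ell)^p=\eta^pm/\sigma$, we have
\begin{equation}\label{rho}
\eta+r\le\frac{\rho(u)}\ell\le(\eta+r)\exp(r)\ \text{ in }Z,\qquad
\frac{\rho(u)|\nabla u|}{u}\le\eta\ \text{ in }\Omega\setminus Z .
\end{equation}
In particular, $|V|\le\rho(u)$. The \emph{contact map} is $T(x)=x+V(x)$. We
write $J=\det DT$, and
\begin{equation*}
\Gamma=\Big\{x\in Z\colon\ r\le p',\ \
H\le(k+1)\,\nu\otimes\nu+\frac1r(I-\nu\otimes\nu)\Big\}.
\end{equation*}

\begin{lemma}\label{jacobian}
In $Z$ we have $|DV|\le C(\eta+r)(1+|H|)$, and
\begin{equation}\label{J}
J=\gamma\det\begin{pmatrix}1+\eta-\eta\kappa&-\eta h^T\\-rh&I-rS\end{pmatrix},
\qquad \gamma=\frac{p-(p-1)r}q .
\end{equation}
Moreover, with $b=-\frac{\tr S}{n-1}=\theta\kappa-\frac e{n-1}$,
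\begin{equation}\label{amgm}
0\le J\le\gamma\,(1+\eta-\eta\kappa)_+(1+rb)_+^{n-1}\quad\text{on }\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{deriv},
\begin{equation*}
DV=-\eta\,\nu\otimes\Big[\frac{1+z}q(pH\nu-\nu)+z(\nu-H\nu)\Big]
-r(I-\nu\otimes\nu)H .
\end{equation*}
Since $q+\eta=p(1+\eta)$ and $q-1=(p-1)(1+\eta)$, the first row of $DT$ is
$\gamma\,((1+\eta)\nu-\eta H\nu)^T$. This proves the first two assertions. On
$\Gamma$ we have $\gamma\ge0$, and the matrix in \eqref{J} is the product of
$\mathrm{diag}(\eta,r,\dots,r)$ and a positive semidefinite matrix. Its
determinant therefore lies between $0$ and $(1+\eta-\eta\kappa)\det(I-rS)$.
The arithmetic--geometric mean inequality gives \eqref{amgm}.
\end{proof}

\begin{lemma}\label{touch}
Let $y\in Z$ and $t>0$. If $u\le4t$ in $B(y,\rho(4t))$, then there is
$x\in\Gamma$ such that $T(x)=y$ and $|x-y|\le4\rho(t)$.
\end{lemma}

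\begin{proof}
Set
\begin{equation*}
\Psi(\tau,x)=u(x)^k\Big(1-\frac{|x-y|}{\rho(\tau)}\Big)-\tau^k .
\end{equation*}
The condition $\Psi(\tau,\cdot)\le0$ in $\R^n$ holds for $\tau=4t$. It fails for
$\tau=u(y)$, since $\rho(u)/\ell>\eta$ at $y$. Let $\tau\in(u(y),4t]$ be the
least number for which it holds. Take $\tau_j\uparrow\tau$ and $x_j$ with
$\Psi(\tau_j,x_j)>0\ge\Psi(\tau,x_j)$. A limit point $x$ of the bounded sequence
$\{x_j\}$ satisfies
\begin{equation*}
\Psi(\tau,x)=0,\qquad \partial_\tau\Psi(\tau,x)\le0 .
\end{equation*}
Writing $\rho=\rho(\tau)$, we see that $0<|x-y|<\rho\le4\rho(t)$, and that
$\tau(1-|\cdot-y|/\rho)^{-\eta}$ touches $u$ from above at $x$.

Define $z>0$ by $1+z=\rho/(\rho-|x-y|)$. Comparing values and gradients at $x$,
we obtain
\begin{equation*}
u=\tau(1+z)^\eta,\qquad \nu=\frac{x-y}{|x-y|},\qquad \ell=\frac{k\rho}{1+z}.
\end{equation*}
Hence $m=u^{p-1}\ell^{-p}=\sigma(1+z)^q$, in agreement with \eqref{def-V}, and
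$|x-y|=r\ell$. Thus $T(x)=y$. Comparing Hessians gives the matrix inequality in
the definition of $\Gamma$. Finally,
$\partial_\tau\Psi(\tau,x)=\tau^{k-1}(z/p'-k)$, so that $r\le p'$.
\end{proof}

\section{The maximum principle and a covering inequality}\label{covering}

In this section $k$ and $\sigma$ are fixed, and $t$ runs over the numbers $2^j$,
$j\in\mathbb Z$. All errors will be estimated by
\begin{equation*}
\Xi(\sigma)=\int_{\{|H|>1,\ \rho(u)\ge\eps\ell\}}
|H|\Big(\frac{\rho(u)}\ell\Big)^{p-\frac14}dx .
\end{equation*}
Since $(\rho(u)/\ell)^p=\eta^pm/\sigma$, Fubini's theorem gives
\begin{equation}\label{Xi}
\int_0^\infty\Xi(\sigma)\,d\sigma\le C\eta^p\int_{\{|H|>1\}}|H|\,m\,dx .
\end{equation}

We begin with the points to which Lemma~\ref{touch} does not apply. Let
$Y=\bigcup_tY_t$, where
\begin{equation*}
Y_t=\Big\{y\in Z\colon\ t\le u(y)<2t,\ \ r(y)\le4\eps,\ \
\sup_{B(y,4\rho(t))}u>4t\Big\}.
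\end{equation*}

\begin{lemma}\label{lemY}
If $\eps$ is small enough, then $|Y|\le C\,\Xi(\sigma)$.
\end{lemma}

\begin{proof}
Fix $t$, and consider a ball of radius $\rho(t)$ which meets $Y_t$. Translate
and rescale so that this ball is $B(0,1)$ and $t=1$. We shall prove that
\begin{equation}\label{Yloc}
|Y_t\cap B(0,1)|\le C\int_{B(0,6)}g\,dx,
\end{equation}
where
\begin{equation*}
g=|H|\,|\nabla u|^{p-\frac14}\,
1_{\{|H|>1,\ \frac12\le u\le4,\ |\nabla u|\ge20\eps\}} .
\end{equation*}
The lemma follows by scaling back and summing, first over a lattice of such
balls and then over $t$.

Let $R\in[5,6]$. By the maximum principle there is $\zeta$ with $|\zeta|=R$ and
$u(\zeta)>4$. Let $y\in Y_t\cap B(0,1)$; by \eqref{rho},
$|\nabla u(y)|\le20\eps$. Parametrize the segment from $y$ to $\zeta$ by the
distance $s\le7$ to $\zeta$, and set
\begin{equation*}
\beta(s)=40\eps\,(7/s)^\lambda,\qquad \lambda=\frac{n-7/4}{n-3/2}<1 .
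\end{equation*}
We take $\eps$ so small that $\int_0^7\beta\,ds\le\frac1{10}$. Move from $y$
towards $\zeta$. As long as $|\nabla u|\le\beta(s)$, we have
$\frac12\le u\le3$. Hence there is a first point $s_0>0$ at which
$|\nabla u|=\beta(s_0)$. Let $s_1>s_0$ be the last point before it at which
$|\nabla u|=\beta(s_0)/2$. Then
\begin{equation*}
\log2\le\int_{s_0}^{s_1}\frac{|H||\nabla u|}{u}\,ds
\le\frac15+2\int_{s_0}^{s_1}|H||\nabla u|\,1_{\{|H|>1\}}\,ds .
\end{equation*}
On $[s_0,s_1]$ we have $|\nabla u|\ge\beta(s)/2\ge20\eps$. As
$\lambda(p-\frac54)\ge n-\frac74$, it follows that
$|\nabla u|\le C|\nabla u|^{p-1/4}s^{n-7/4}$ there. Thus
\begin{equation*}
c\le\int_0^{|y-\zeta|}g\Big(\zeta+s\frac{y-\zeta}{|y-\zeta|}\Big)
s^{n-\frac74}\,ds .
\end{equation*}
Integrating in $y$, in polar coordinates centered at $\zeta$, we obtain
\begin{equation*}
|Y_t\cap B(0,1)|\le C\int_{B(0,6)}\frac{g(x)\,dx}{|x-\zeta|^{3/4}}
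\le C\int_{B(0,6)}\frac{g(x)\,dx}{\big||x|-R\big|^{3/4}} .
\end{equation*}
Averaging over $R\in[5,6]$ yields \eqref{Yloc}.
\end{proof}

All cutoff functions of $r$ below are fixed smooth functions of $r/\eps$ with
values in $[0,1]$. Let $\psi_0$ be non-increasing, equal to $1$ on $[0,3\eps]$
and to $0$ on $[4\eps,\infty)$. Put $\psi=\psi_0(r)$ in $\Omega$ and $\psi=0$
elsewhere. We recall that, by Piola's identity, any locally Lipschitz vector
field $W$ satisfies
\begin{equation}\label{piola}
\det(I+DW)-1=\dv\big(N(DW)W\big),\qquad N(A)=\int_0^1\adj(I+sA)\,ds,
\end{equation}
in the sense of distributions.

\begin{lemma}\label{lemE}
If $\eps$ is small enough, there is a set $E$ with $|E|\le C\,\Xi(\sigma)$ such
that the following statements hold, where $Z^*=\{2\eps<r<5\eps\}\setminus E$.

$(i)$ $|H|\le1$ almost everywhere in $Z^*$.

$(ii)$ If $x,y\in\Omega\setminus E$, $t\le u(y)<2t$, $r(y)\le4\eps$ and
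$|x-y|\le4\rho(t)$, then $r(x)<5\eps$.

$(iii)$ We have
\begin{equation*}
\Big|\int_{Z^*}\big[(\psi\circ T-\psi)J-\nabla\psi\cdot N(DV)V\big]dx\Big|
\le C\,\Xi(\sigma).
\end{equation*}
\end{lemma}

\begin{proof}
Let $W=\vartheta(r)V$, where $\vartheta=1$ on $[2\eps,5\eps]$ and $\vartheta$ is
supported in $[\eps,6\eps]$. Choose a smooth $\varphi\ge0$ supported in
$[\frac12,2]$ with $\sum_t\varphi(\cdot/t)=1$ on $(0,\infty)$, and put
$\psi_t=\varphi(u/t)\psi$. Let $\xi_t$ be a smooth cutoff function of
$(u/t,r/\eps)$ which equals $1$ if $\frac1{16}\le u/t\le16$ and $r\le6\eps$, and
vanishes unless $\frac1{32}\le u/t\le32$ and $r\le7\eps$. Put $W_t=\xi_tW$, so
that $|W_t|\le32\rho(t)$. The map
\begin{equation*}
g_t=\Big(\xi_t,\ \ \xi_t\frac ut,\ \ \xi_t\frac{\max(r,\eps)}\eps,\ \
\psi_t,\ \ \frac{W_t}{\rho(t)}\Big),
\end{equation*}
extended by zero, is Lipschitz and compactly supported in $\R^n$. By
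\eqref{deriv}, $|\nabla r|\le C(\eta+r)(1+|H|)/\ell$ in $Z$. Together with
\eqref{rho} and Lemma~\ref{jacobian}, this gives
\begin{equation*}
|Dg_t|\le\frac{C\eps}{\rho(t)}(1+F_t),\qquad
F_t=|H|\,1_{\{|H|>1,\ \eps\le r\le7\eps,\ t/32\le u\le32t\}},
\end{equation*}
where $C$ does not depend on $\eps$.

Let $E_t$ be the bounded open set where the Hardy--Littlewood maximal function
of $F_t$ exceeds $1$. It contains almost all of $\{F_t>0\}$. By the weak type
$(1,1)$ inequality and \eqref{rho}, $\sum_t|E_t|\le C\,\Xi(\sigma)$. The
pointwise estimate of increments by the maximal function of the gradient (see
\cite{AF}) shows that
\begin{equation}\label{lip}
|g_t(x)-g_t(x')|\le C\eps\,\frac{|x-x'|}{\rho(t)},\qquad x,x'\notin E_t,
\end{equation}
again with $C$ independent of $\eps$. Let $\eps$ be small. If $x,x'\notin E_t$,
$|x-x'|\le32\rho(t)$ and $\xi_t(x)=1$, then the first three components of
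\eqref{lip} yield
\begin{equation}\label{compare}
\frac12\le\frac{u(x')}{u(x)}\le2,\qquad
|\max(r(x'),\eps)-\max(r(x),\eps)|\le\frac\eps2 .
\end{equation}

Extend $\psi_t$ and $W_t$ from $\R^n\setminus E_t$ to Lipschitz functions
$\tilde\psi_t$ and $\tilde W_t$ on $\R^n$ with
\begin{equation*}
0\le\tilde\psi_t\le1,\quad |\nabla\tilde\psi_t|\le\frac C{\rho(t)},\quad
|\tilde W_t|\le32\rho(t),\quad |D\tilde W_t|\le\frac12 .
\end{equation*}
Then $T_t=\mathrm{id}+\tilde W_t$ is a bi-Lipschitz homeomorphism of $\R^n$.
The function
\begin{equation*}
I_t=(\tilde\psi_t\circ T_t-\tilde\psi_t)\det DT_t
-\nabla\tilde\psi_t\cdot N(D\tilde W_t)\tilde W_t
\end{equation*}
is bounded by $C$. A change of variables and \eqref{piola} show that
$\int I_t\,dx=0$.

Set $E_t'=E_t\cup T_t^{-1}(E_t)$ and $E=\bigcup_tE_t'$. Then
$|E|\le\sum_t|E_t'|\le C\,\Xi(\sigma)$. Statement $(i)$ is clear, and $(ii)$
follows from \eqref{compare}.

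Almost everywhere outside $E_t'$, the tildes in $I_t$ may be omitted. At such a
point $x$, if $I_t(x)\ne0$, then $W_t(x)\neq0$ and $\psi_t$ is non-zero at $x$
or at $T_t(x)$. By \eqref{compare}, $x$ then belongs to
\begin{equation*}
U_t=\{t/4\le u\le4t,\ \eps<r<6\eps\},
\end{equation*}
near which $W_t=W$. The sets $U_t$ have bounded overlap. Hence
\begin{equation*}
\sum_t\Big|\int_{U_t\setminus E}I_t\,dx\Big|
\le C\sum_t\big(|E_t'|+|E\cap U_t|\big)\le C\,\Xi(\sigma).
\end{equation*}
If $x\notin E$ and $\eps<r(x)<6\eps$, then \eqref{compare} holds with
$x'=x+W(x)$. Thus $x\in U_t$ whenever $\psi_t(x)\neq0$ or $\psi_t(x')\neq0$.
For almost all such $x$ it follows that
\begin{equation*}
\sum_t1_{U_t}I_t=\big(\psi(x')-\psi(x)\big)\det(I+DW)-\nabla\psi\cdot N(DW)W .
\end{equation*}
By \eqref{compare} again, this vanishes unless $2\eps<r(x)<5\eps$, and there
$W=V$. This proves $(iii)$.
\end{proof}

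We now fix $\eps\le\frac1{10}$ as in the last two lemmas. Note that a point of
$Z$ with $|H|\le1$ and $r\le5\eps$ belongs to $\Gamma$. Define $\Pi=0$ outside
$Z$, and in $Z$ let
\begin{equation}\label{Pi}
\Pi=-\dv(\psi V)+
\begin{cases}
\psi\,(J-1)+\nabla\psi\cdot N(DV)V,&|H|\le1,\\
J\,1_\Gamma-\psi,&|H|>1 .
\end{cases}
\end{equation}
The value of $\Pi$ depends only on $k$, $z$ and $H$, and it is a polynomial in
$H$ for $|H|\le1$. If $H=0$, then $DV$ is a multiple of $\nu\otimes\nu$, so that
$J-1=\dv V$, $N(DV)V=V$, and $\Pi=0$. Using also \eqref{amgm}, where
$\kappa\le k+1$ and $b\le\theta\kappa$, we obtain
\begin{equation}\label{Pibound}
|\Pi|\le C_k|H|\,1_Z\quad\text{in }B_0 .
\end{equation}
Outside $B_0$ the function $\Pi$ is bounded. By \eqref{finite}, it is integrable.

\begin{lemma}\label{cover}
We have $\int\Pi\,dx\ge-C\,\Xi(\sigma)$.
\end{lemma}

\begin{proof}
By Lemmas \ref{touch} and \ref{lemE}$(ii)$, every $y\in Z\setminus(E\cup Y)$
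with $\psi(y)>0$ is the image under $T$ of a point of
$\Gamma\cap(E\cup\{r<5\eps\})$. By the area formula,
\begin{equation*}
\int_Z\psi\,dy\le|E|+|Y|+\int_{\Gamma\cap(E\cup\{r<5\eps\})}(\psi\circ T)J\,dx .
\end{equation*}
Where $|H|>1$, we bound the last integrand by $J$. On $E\cap\{|H|\le1\}$ it is
at most $C$. The remaining points either satisfy $r\le2\eps$, so that
$\psi\circ T\le1=\psi$, or lie in $Z^*$, where we use
Lemma~\ref{lemE}$(i)$ and $(iii)$. Since $\psi J+\nabla\psi\cdot N(DV)V$ is
bounded on $\{|H|\le1\}$, we conclude that
\begin{equation*}
\int_Z\psi\,dx\le\int_{\Gamma\cap\{|H|>1\}}J\,dx
+\int_{Z\cap\{|H|\le1\}}\big(\psi J+\nabla\psi\cdot N(DV)V\big)dx
+C\,\Xi(\sigma).
\end{equation*}

It remains to check that $\int_Z\dv(\psi V)\,dx=0$. The integrand is bounded by
the integrable function $C(1+|H|)1_Z$. Let $\chi$ be smooth, equal to $0$ on
$[0,1]$ and to $1$ on $[2,\infty)$. The field $\chi(u/\tau)\psi V$ is Lipschitz
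with compact support in $\Omega$, and
$|\nabla\chi(u/\tau)\cdot\psi V|\le C\,1_{Z\cap\{u\le2\tau\}}$. Letting
$\tau\to0$ completes the proof.
\end{proof}

\section{Pointwise estimates of the averaged Jacobian}\label{pointwise}

At a fixed point, $\sigma=m(1+z)^{-q}$. Therefore
\begin{equation}\label{P}
\int_0^\infty\Pi\,d\sigma=m\,P_k(H),\qquad
P_k(H):=\int_0^\infty\Pi\,\frac{q\,dz}{(1+z)^{q+1}} .
\end{equation}
Our goal here is an upper bound for $P_k(H)$ when $e\ge0$. Set
\begin{equation*}
G(s)=\frac{s^2}{1+|s|},\qquad U=|S+bI|^2+|h|^2,\qquad
\Lambda_k=\eta^3\int_0^{3\eps k}\frac{z^2\,dz}{(1+z)^q},
\end{equation*}
and write $G(H)=G(|H|)$. Clearly $\Lambda_k\le C\eta^2$.

We first consider the right-hand side of \eqref{amgm} with $e=0$. Let $\chi$ be
either $\psi_0$ or $\chi_0:=1_{[0,p']}$. With $r=\eta z$ as before, define
\begin{align*}
R^\chi(\kappa)&=(1+\eta-\eta\kappa)_+\int_0^\infty\chi(r)\,
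\frac{(p-(p-1)r)(1+r\theta\kappa)_+^{n-1}}{(1+z)^{q+1}}\,dz-1,\\
\phi^\chi(\kappa)&=(p-1)\,\eta^2\int_0^\infty\chi(r)\,
\frac{z\,(1+r\theta\kappa)_+^{n-2}}{(1+z)^q}\,dz,\\
Q(r,\kappa)&=(1+r\theta\kappa)_+^{n-1}(1-r+r\kappa).
\end{align*}

\begin{lemma}\label{radial}
For $\kappa\le k+1$,
\begin{equation}\label{identity}
R^\chi(\kappa)=\kappa(\delta\kappa-1)\,\phi^\chi(\kappa)
+\int_{(0,\infty)}\frac{Q(r,\kappa)}{(1+z)^q}\,d\chi(r).
\end{equation}
For $\kappa\le1$,
\begin{equation}\label{neg}
\kappa(\delta\kappa-1)\,\phi^\chi(\kappa)\le-\phi^\chi(0)\,\kappa
-c\Lambda_kG(\kappa)+C\delta\min(\eta^2\kappa^2,1).
\end{equation}
For $\kappa\le k+1$,
\begin{equation}\label{full}
R^{\chi_0}(\kappa)\le-\phi^{\chi_0}(0)\,\kappa-c\Lambda_kG(\kappa)
+C\delta\min(\eta^2\kappa^2,1)+C\eta^p .
\end{equation}
\end{lemma}

\begin{proof}
Put $s=\eta(\kappa-1)$. Using $q-1=(p-1)(1+\eta)$, we find
\begin{equation*}
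s(1+z)-q(1+sz)+(1-s)(p-(p-1)r)=-(p-1)\eta\kappa\,(1+z).
\end{equation*}
Since $(n-1)\theta=p-1$ and $s-\eta\theta\kappa=\eta(\delta\kappa-1)$, it
follows that
\begin{align*}
\frac d{dz}\frac{Q(r,\kappa)}{(1+z)^q}
&+(1-s)\frac{(p-(p-1)r)(1+r\theta\kappa)_+^{n-1}}{(1+z)^{q+1}}\\
&=(p-1)\,\eta^2\kappa(\delta\kappa-1)\,
\frac{z\,(1+r\theta\kappa)_+^{n-2}}{(1+z)^q}.
\end{align*}
Multiplying by $\chi(r)$ and integrating, we obtain \eqref{identity}.

For $\kappa\le1$ we have $\phi^\chi(\kappa)\le C\eta^2\min(1,(\eta\kappa)^{-2})$.
The function $\kappa[(1+r\theta\kappa)_+^{n-2}-1]$ is non-negative, and it is at
least $c\,r\,G(\kappa)$ for $r\le1$, because $n\ge3$. Hence
$\kappa(\phi^\chi(\kappa)-\phi^\chi(0))\ge c\Lambda_kG(\kappa)$, and \eqref{neg}
follows.

If $\chi=\chi_0$, the last term in \eqref{identity} equals
$-(1+p'k)^{-q}Q(p',\kappa)$. For $\kappa\le0$ this is $O(\eta^p)$, which proves
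\eqref{full} in that case.

For $0\le\kappa\le k+1$, the function $R^{\chi_0}$ is a polynomial
$\sum_{j=0}^nc_j\kappa^j$. By its definition, $c_n\le0$. We read off the other
coefficients from \eqref{identity}. For $1\le j\le n-1$, the coefficient of
$\kappa^j$ in $Q(p',\kappa)$ is
\begin{equation*}
(p')^j\theta^{j-1}\Big[\binom{n-1}{j-1}-\frac1{n-1}\binom{n-1}j\Big]\ge0 .
\end{equation*}
Thus the last term in \eqref{identity} contributes $O(\eta^p)$ to $c_0$, and a
non-positive amount to $c_1,\dots,c_{n-1}$. The term
$\delta\kappa^2\phi^{\chi_0}(\kappa)$ contributes at most
\begin{equation*}
C\delta\eta^j\int_0^\infty\frac{z^{j-1}\,dz}{(1+z)^q}\le C\delta\eta^j
\end{equation*}
to $c_j$ for $2\le j\le n-1$. All coefficients of $-\kappa\phi^{\chi_0}(\kappa)$
are non-positive; the linear one is $-\phi^{\chi_0}(0)$, and the quadratic one
is at most $-c\Lambda_k$. As $2\le n-1$ and $\eta\kappa\le2$, we obtain
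\eqref{full}.
\end{proof}

\begin{lemma}\label{scalar}
For $k\ge C$ there is a number $\alpha_k\in[c\eta^2,C\eta^2]$ such that, for all
symmetric $H$ with $e\ge0$,
\begin{equation}\label{Pk}
\begin{aligned}
P_k(H)\le{}&-\alpha_k\kappa-c\Lambda_kG(\kappa)
-c\eta^2U\,1_{\{k\ge C(1+|H|)\}}\\
&+C\eta^pG(H)+C\delta\min(\eta^2\kappa^2,1)\\
&+Ce\min\big(\eta,\eta^2(1+|H|)\big)+(C\eta^2\kappa-1)1_{\{\kappa>k+1\}} .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation*}
\int_0^\infty\psi V\,d\sigma=-\beta_k|\nabla u|^{p-2}\nabla u,\qquad
\beta_k=\int_0^\infty\psi_0(r)\,r\,\frac{q\,dz}{(1+z)^{q+1}}\le C\eta .
\end{equation*}
By \eqref{def-e}, the term $-\dv(\psi V)$ in \eqref{Pi} contributes $\beta_ke$
to $P_k$.

Let $\chi=\psi_0$ if $|H|\le1$, and $\chi=\chi_0$ otherwise. Write
\begin{equation*}
\int_0^\infty\chi(r)\,J\,1_\Gamma\,\frac{q\,dz}{(1+z)^{q+1}}
=1+R^\chi(\kappa)-D_1-D_2 .
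\end{equation*}
Here $D_1$ is the increase of the integral when $J1_\Gamma$ is replaced by the
right-hand side of \eqref{amgm}, and $D_2$ is the further increase when $b$ is
replaced by $\theta\kappa\ge b$. Both are integrals of non-negative functions.

If $k\ge C(1+|H|)$ and $1\le z\le2$, then the point belongs to $\Gamma$, and the
matrix in \eqref{J} is close to the identity. Its determinant is
\begin{align*}
\big(1+\eta-\eta\kappa&-\eta r\,h^T(I-rS)^{-1}h\big)\det(I-rS)\\
&\le(1+\eta-\eta\kappa)(1+rb)^{n-1}-c\eta^2U .
\end{align*}
Hence
\begin{equation}\label{D1}
D_1\ge c\eta^2U\,1_{\{k\ge C(1+|H|)\}} .
\end{equation}
By convexity,
$(1+r\theta\kappa)_+^{n-1}-(1+rb)_+^{n-1}\ge re\,(1+rb)_+^{n-2}$. Also
$\chi\ge\psi_0$, and for $r\le4\eps$,
\begin{equation*}
\gamma\,(1+\eta-\eta\kappa)_+(1+rb)_+^{n-2}\ge1-C(\eta+r)(1+|H|).
\end{equation*}
Since $q\ge\frac{11}4$, these inequalities give
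$D_2\ge\beta_ke-C\eta^2(1+|H|)e$. Thus
\begin{equation}\label{D2}
\beta_ke-D_2\le Ce\min\big(\eta,\eta^2(1+|H|)\big).
\end{equation}

Suppose that $|H|\le1$. By \eqref{identity},
\begin{equation*}
P_k(H)=\kappa(\delta\kappa-1)\,\phi^{\psi_0}(\kappa)+\beta_ke-D_1-D_2+L(H),
\end{equation*}
where
\begin{equation*}
L(H)=\int\frac{Q(r,\kappa)}{(1+z)^q}\,d\psi_0(r)
+\int_0^\infty\big(1-\psi+\nabla\psi\cdot N(DV)V\big)\frac{q\,dz}{(1+z)^{q+1}} .
\end{equation*}
Only $r\ge3\eps$ contributes to $L$, and only $r\le4\eps$ contributes to its
dependence on $H$. Therefore $L$ is a polynomial in $H$ of degree at most $n$,
with coefficients $O(\eta^p)$. We have $L(0)=P_k(0)=0$. Moreover, $L$ is
invariant under the orthogonal maps which fix $\nu$, so its linear part is a
combination of $\kappa$ and $\tr S$, or equivalently of $\kappa$ and $e$. Hence
\begin{equation*}
L(H)\le l_k\kappa+C\eta^p(e+|H|^2),\qquad |l_k|\le C\eta^p .
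\end{equation*}
Put $\alpha_k=\phi^{\psi_0}(0)-l_k$, which is comparable to $\eta^2$ for large
$k$. Now \eqref{Pk} follows from \eqref{neg}, \eqref{D1} and \eqref{D2}.

Suppose that $|H|>1$. Then
\begin{equation*}
P_k(H)=R^{\chi_0}(\kappa)+\beta_ke-D_1-D_2+O(\eta^p).
\end{equation*}
If $\kappa\le k+1$, we use \eqref{full}, together with
$|\phi^{\chi_0}(0)-\alpha_k|\le C\eta^p$ and $1+|\kappa|\le CG(H)$. If
$\kappa>k+1$, then $R^{\chi_0}(\kappa)=-1$, while
$\alpha_k\kappa+c\Lambda_kG(\kappa)\le C\eta^2\kappa$. In both cases \eqref{Pk}
follows.
\end{proof}

\section{An integral inequality for admissible functions}\label{integral}

We now choose $p_0$, and combine the results of the last two sections.

\begin{theorem}\label{key}
There is $p_0=p_0(n)\in[n-\frac14,n)$ such that, for $p_0<p\le n$ and every
admissible $w$,
\begin{equation}\label{keyineq}
\int_{B_0\cap\{w>a\}}|\nabla w|^{p-2}\nabla w\cdot\nabla\log|\nabla w|\,dx
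\le C_w,\qquad 0<a<a_0 .
\end{equation}
Here the integrand is taken to be $0$ where $\nabla w=0$.
\end{theorem}

\begin{proof}
The integrand equals $\kappa m$. We first show that the exterior of $B_0$
contributes little in Lemma~\ref{cover}. For $|x|>1$ we have $|H|\le1$, so that
by \eqref{piola},
\begin{equation*}
\Pi=\dv\big(\psi\,(N(DV)-I)V\big).
\end{equation*}
Let $\chi\in C_c^\infty(B(0,3))$ equal $1$ in $B(0,2)$. Then
\begin{equation*}
\int_{\R^n\setminus B_0}\Pi\,dx=\int_{B(0,3)\setminus B_0}
\big[\chi\Pi+\psi\,\nabla\chi\cdot(N(DV)-I)V\big]dx .
\end{equation*}
In $B(0,3)\setminus B_0$ we have $|H|+m+\ell\le C_w$. There $\Pi$ is bounded by
$C_w$, and it equals $J-1-\dv V$ when $\eta+r$ is sufficiently small. Hence the
last integrand is at most $C_w(\eta+r)^21_Z$ in absolute value, and its integral
in $\sigma$ is $O_w(\eta^2)$.

Integrate Lemma~\ref{cover} over $\sigma\in(0,\infty)$. Fubini's theorem applies
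in $B_0$ by \eqref{Pibound} and \eqref{finite}. Using \eqref{Xi} and \eqref{P},
we obtain
\begin{equation}\label{eachk}
\int_{B_0}P_k(H)\,m\,dx\ge-C\eta^p\int_{B_0}G(H)\,m\,dx-C_w\eta^2 .
\end{equation}

Next we substitute \eqref{Pk} and integrate over $k\in[k_0,\infty)$, where $k_0$
is large. By \eqref{finite}, every term of \eqref{Pk} is absolutely integrable
with respect to $m\,dx\,dk$. The last term has a non-positive integral in $k$,
since for $\kappa>k_0+1$,
\begin{equation*}
\int_{k_0}^{\kappa-1}\Big(\frac{C\kappa}{k^2}-1\Big)dk
=(\kappa-1-k_0)\Big(\frac{C\kappa}{k_0(\kappa-1)}-1\Big)\le0 .
\end{equation*}
Furthermore,
\begin{gather*}
\int_{k_0}^\infty\min(\eta^2\kappa^2,1)\,dk\le CG(\kappa),\qquad
\int_{k_0}^\infty\eta^21_{\{k\ge C(1+|H|)\}}\,dk\ge\frac c{k_0(1+|H|)},\\
\int_{k_0}^\infty\min\big(\eta,\eta^2(1+|H|)\big)\,dk\le C\log(2+|H|).
\end{gather*}
Put $A=\int_{k_0}^\infty\alpha_k\,dk>0$ and
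$\Lambda=\int_{k_0}^\infty\Lambda_k\,dk\le C/k_0$. Since
\begin{equation*}
G(H)\le C\Big(G(\kappa)+\frac U{1+|H|}+e\Big),
\end{equation*}
we deduce from \eqref{eachk} that
\begin{equation}\label{absorb}
A\int_{B_0}\kappa\,m\,dx+\Theta\int_{B_0}G(H)\,m\,dx
\le C_w+C\int_{B_0}e\log(2+|H|)\,m\,dx,
\end{equation}
where
\begin{equation*}
\Theta=c\Lambda-C(k_0^{1-p}+\delta),
\end{equation*}
and $c,C$ depend only on $n$.

Consider first $p=n$, so that $\delta=0$. If $n\ge4$, then
$\Lambda\ge ck_0^{-2}$, whereas $k_0^{1-p}\le k_0^{-3}$. If $n=3$, then
$(1+z)^q\le C(1+z)^3$ for $z\le k$, so that $\Lambda_k\ge c\eta^3\log k$ for
large $k$. Hence $\Lambda\ge ck_0^{-2}\log k_0$, whereas $k_0^{1-p}=k_0^{-2}$.
In both cases we can fix $k_0=k_0(n)$ so that $\Theta>0$. With $k_0$ fixed,
$\Theta$ is continuous in $p$. Therefore $\Theta>0$ for $p_0<p\le n$, with some
$p_0=p_0(n)<n$.

Since $0\le e\le C_w$, we have $Ce\log(2+|H|)\le\Theta\,G(H)+C_we$. Now
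\eqref{keyineq} follows from \eqref{absorb} and \eqref{finite}.
\end{proof}

\begin{cor}\label{nomass}
Let $p_0<p\le n$, and let $w$ be admissible. Suppose that
\begin{equation}\label{decay}
M(\tau):=\sup_{\{0<w<2\tau\}}|\nabla w|\to0\quad\text{as }\tau\to0 .
\end{equation}
Then the measure $\mu_w=\Delta_pw$ does not charge $\{w=0\}$.
\end{cor}

\begin{proof}
Let $v=\log|\nabla w|$ and $X=|\nabla w|^{p-2}\nabla w$. The field $vX$, set
equal to $0$ at critical points, is a $C^1$ function of
$|\nabla w|^{(p-2)/2}\nabla w$ with zero derivative at the origin. By (A1), it
belongs to $W^{1,2}_{\mathrm{loc}}(\{w>0\})$. Its divergence is
$X\cdot\nabla v+v\,\Delta_pw$ where $\nabla w\ne0$, and $0$ at almost all other
points.

Let $2\tau<a_0$ and $\zeta=\min((w-\tau)_+/\tau,1)$. Averaging \eqref{keyineq}
over $a\in[\tau,2\tau]$ and integrating by parts, we obtain
\begin{equation*}
\int_{\partial B_0}vX\cdot\frac x{|x|}\,d\mathcal H^{n-1}
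-\int_{B_0}\zeta v\,\Delta_pw\,dx
-\frac1\tau\int_{\{\tau<w<2\tau\}}v\,|\nabla w|^p\,dx\le C_w .
\end{equation*}
The first two terms are bounded below, because $v$ is bounded above and
$\mu_w(B_0)<\infty$. Testing the equation with $1-\zeta$ gives
\begin{equation*}
\frac1\tau\int_{\{\tau<w<2\tau\}}|\nabla w|^p\,dx
=\int(1-\zeta)\,d\mu_w\ge\mu_w(\{w=0\}).
\end{equation*}
Hence $\mu_w(\{w=0\})\log(1/M(\tau))\le C_w$ for small $\tau$. It remains to let
$\tau\to0$.
\end{proof}

\section{General subsolutions and sets of zero density}\label{general}

In this section $u\ge0$ is an arbitrary solution of \eqref{eq}, and constants
may depend on $u$. We need the upper estimate of Kilpel\"ainen and Mal\'y
\cite{KM}: if $v\ge0$ is $p$-superharmonic in $B(x,3r)$ and $-\Delta_pv=\mu$,
then
\begin{equation}\label{wolff}
v(x)\le C_{n,p}\Big[\inf_{B(x,r)}v+\int_0^{2r}
\Big(\frac{\mu(B(x,s))}{s^{n-p}}\Big)^{\frac1{p-1}}\frac{ds}s\Big].
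\end{equation}

\begin{lemma}\label{growth}
If $u(x)=0$ and $\mu(B(x,r))=o(r^{n-1})$ as $r\to0$, then
$\sup_{B(x,r)}u=o(r)$.
\end{lemma}

\begin{proof}
Let $\phi(r)=r^{-1}\sup_{B(x,r)}u$, and suppose that $\limsup_{r\to0}\phi(r)>0$.
Then there are $r_j\to0$ such that $\phi(r_j)\ge c$ and, for each $R\ge1$,
$\phi(Rr_j)\le2\phi(r_j)$ for large $j$. Indeed, if the upper limit is finite,
take a sequence which realizes it. Otherwise take $r_j$ with
$2\phi(r_j)\ge\sup_{[r_j,r_0]}\phi$, where $r_0$ is small and fixed.

Set $u_j=u(x+r_j\,\cdot)/(r_j\phi(r_j))$ and $\mu_j=\Delta_pu_j$, and write
$B_R=B(0,R)$. For fixed $R\ge1$ and large $j$,
\begin{equation*}
\sup_{B_1}u_j=1,\qquad \sup_{B_R}u_j\le2R,\qquad
\sup_{0<s\le R}\frac{\mu_j(B_s)}{s^{n-1}}=o(1).
\end{equation*}
Let $v_j$ be $p$-harmonic in $B_R$ with $v_j-u_j\in W^{1,p}_0(B_R)$. Then
$u_j\le v_j\le2R$, and since $p\ge2$,
\begin{equation*}
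c\int_{B_R}|\nabla(v_j-u_j)|^p\,dx\le\int_{B_R}(v_j-u_j)\,d\mu_j\to0 .
\end{equation*}
Thus a subsequence of $\{u_j\}$ converges in $L^p_{\mathrm{loc}}(\R^n)$ to a
non-negative entire $p$-harmonic function. By Liouville's theorem this is a
constant $c_0$. The local supremum estimate for the subsolutions $(u_j-c_0)_+$
shows that $\sup_{B_R}u_j\to c_0$ for every $R$. Hence $c_0=1$ and
$M_j:=\sup_{B_3}u_j\to1$. Applying \eqref{wolff} to $M_j-u_j$ at the origin with
$r=1$, we get $M_j\le C(M_j-1)+o(1)$, which is impossible.
\end{proof}

\begin{lemma}\label{modify}
Let $B=B(0,1)$, $\overline B\subset O$, and let $K\subset B$ be compact and
non-empty. Put $d=\dist(\cdot,K)$. Suppose that $u=0$ on $K$, and that $u/d\to0$
uniformly as $d\to0$. Then there is an admissible function $w$ satisfying
\eqref{decay}, such that $w=0$ on $K$ and $\mu_w(K)\ge\mu(K)$.
\end{lemma}

\begin{proof}
Let $M=1+\sup_Bu$. We can choose a continuous, concave, increasing function
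$\omega$ on $[0,\infty)$ with $\omega(0)=0$, so that $\Phi(s)=\int_0^s\omega$
satisfies
\begin{equation*}
4u\le\Phi(d)\ \text{ in }B,\qquad \Phi(d)\ge M\ \text{ on }\partial B .
\end{equation*}
We have $s\omega(s)/2\le\Phi(s)\le s\omega(s)$ and $s\omega'(s)\le\omega(s)$.
Since $|\nabla d|=1$ almost everywhere and $\Delta d\le(n-1)/d$ outside $K$, it
follows that
\begin{equation*}
\Delta_p\Phi(d)\le(n+p-2)\,\omega(d)^{p-1}/d\quad\text{weakly in }B\setminus K .
\end{equation*}
Take $\varrho\in C^\infty(\R^n\setminus K)$ with
$\Phi(d)/4\le\varrho\le\Phi(d)/2$. Take a smooth non-decreasing function $\beta$
equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Consider the equation
\begin{equation}\label{penal}
\Delta_pw=C_0\,\frac{\beta(w/\varrho)}\varrho\,
\frac{|\nabla w|^p}{(1+|\nabla w|^2)^{p/2}}\quad\text{in }B\setminus K .
\end{equation}
Then $u$ is a weak subsolution, and $\Phi(d)$ is a weak supersolution if $C_0$
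is large.

In $B\cap\{d>1/j\}$ the right-hand side of \eqref{penal} is bounded. The method
of sub- and supersolutions \cite{DH} gives a solution there which lies between
$u$ and $\Phi(d)$ and has boundary values $\min(M,\Phi(d))$. Let $j\to\infty$,
and use the interior and boundary $C^{1,\alpha}$ estimates of \cite{T},
\cite{L}. We obtain a solution $w\in C^1(\overline B\setminus K)$ of
\eqref{penal} with
\begin{equation*}
u\le w\le\min(M,\Phi(d))\ \text{ in }B\setminus K,\qquad
w=M\ \text{ on }\partial B .
\end{equation*}
Set $w=0$ on $K$. Then $w$ is continuous, and it is $p$-subharmonic in $B$, being
the uniform limit of the $p$-subharmonic functions $(w-\tau)_+$.

Where $w>0$ and $\nabla w\ne0$, the solution is smooth by Schauder theory. The
right-hand side of \eqref{penal} is a locally Lipschitz function of $x$, $w$ and
$|\nabla w|^{(p-2)/2}\nabla w$. Hence the usual difference quotient argument for
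$p\ge2$ gives the Sobolev regularity in (A1). The bound in (A2) holds because
$w\le4\varrho$.

Let us verify \eqref{decay}. If $s=d(x)>0$ is small, the function
$\hat w=w(x+s\,\cdot)/\Phi(s)$ satisfies $0\le\hat w\le C$ and
$|\Delta_p\hat w|\le C|\nabla\hat w|^p$ in $B(0,\frac12)$. By the gradient
estimate of \cite{T} for bounded solutions, $|\nabla\hat w(0)|\le C$. Thus
$|\nabla w|\le C\omega(d)$ near $K$. Near a zero in $B\setminus K$ the function
$w$ is $p$-harmonic, so it vanishes identically there. Consequently, for each
$s>0$ the set $\{x\in\overline B\colon w>0,\ d\ge s\}$ is compact, and $w$ is
bounded away from zero on it. This proves \eqref{decay}.

Next we compare the measures. For $0\le\chi\in C_c^\infty(B)$, test the
equations for $w$ and $u$ with $\chi\zeta$, where $\zeta=(1-(w-u)/\tau)_+$. By
the monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$,
\begin{equation*}
\int\chi\zeta\,d(\mu_w-\mu)\ge-\int\zeta\,
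\big(|\nabla w|^{p-2}\nabla w-|\nabla u|^{p-2}\nabla u\big)\cdot\nabla\chi\,dx .
\end{equation*}
The right-hand side tends to $0$ as $\tau\to0$, since $\nabla w=\nabla u$ almost
everywhere on $\{w=u\}$. Hence $\mu_w\ge\mu$ on $\{w=u\}\supset K$.

Finally, Hopf's lemma for $M-w$ gives $R_0<1$ such that $w>0$ and
$x\cdot\nabla w>0$ for $R_0\le|x|\le1$. Let $\vartheta$ be a smooth, radially
non-decreasing function which equals $0$ near $\overline{B(0,R_0)}$ and $1$ near
$\R^n\setminus B$. Replace $w$ by $(1-\vartheta)w+\vartheta M|x|/R_0$. The radial
derivative remains positive for $|x|\ge R_0$. Thus (A3) holds, and the other
required properties are preserved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p_0$ be given by Theorem~\ref{key}, and suppose that \eqref{density} fails.
By Lemma~\ref{growth} and Egorov's theorem, there is a compact set
$K\subset\{u=0\}$ with $\mu(K)>0$ such that $r^{-1}\sup_{B(x,r)}u\to0$ uniformly
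in $x\in K$. Passing to a subset and rescaling, we may assume that
$K\subset B(0,1)$ and $\overline{B(0,1)}\subset O$. Lemma~\ref{modify} gives an
admissible function $w$ which satisfies \eqref{decay} and
$\mu_w(\{w=0\})\ge\mu(K)>0$. This contradicts Corollary~\ref{nomass}.
\end{proof}

\begin{rmk}
{\rm Continuity of $u$ is not required in Theorem~\ref{main}. Since $\mu$ does
not charge sets of zero $p$-capacity, Corollary~\ref{maincor} applies for
$p_0<p\le n$ also to the boundary measure of the $p$-Green function of any
bounded domain, regular or not.}
\end{rmk}

\end{document}
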